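# Ivanov's metaconjecture for cocompact graphs, and two conjectures of Brendle and Margalit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a finite-type surface of complexity at least two. Let $X$ be any connected graph of curve systems on which a finite-index subgroup of the mapping class group acts with finitely many orbits of edges. We prove that every automorphism of $X$ induces an automorphism of the curve graph. For graphs of multicurves we obtain a necessary and sufficient condition for Ivanov's metaconjecture to hold, and for graphs of single curves it always holds. This determines the automorphism group of the $k$-curve graph for all $k$ and all such $S$. We also prove the Brendle–Margalit conjecture on complexes of regions, and their conjectured sharp bound for commensurators of normal subgroups.

## 1. Introduction

Let $S=S_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures and complexity $\xi(S)=3g-3+n\ge 2$. A *curve* is an isotopy class of essential non-peripheral simple closed curves. Two curves *cross* if their geometric intersection number is positive. Let $\mathcal C(S)$ be the curve graph.

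By Ivanov, Korkmaz and Luo [Iv2, Ko, Lu], the map $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,\mathcal C(S)$ is an isomorphism, with two exceptions. For $S_{2,0}$ and $S_{1,2}$ the kernel is generated by the hyperelliptic involution, and for $S_{1,2}$ the image has index 5. Ivanov's metaconjecture [Iv3] asserts that every sufficiently rich object naturally associated to $S$ has automorphism group $\mathrm{Mod}^\pm(S)$, and that this can be proved by reduction to $\mathcal C(S)$.

### Known results

The metaconjecture has been verified for many individual graphs; see for example [SS, Ma1, Ir, Bo]. The strongest results for general families are the following.

- Brendle and Margalit [BM] treat *complexes of regions* in closed surfaces, whose vertices are connected subsurfaces and whose edges record disjointness. They require a vertex lying in a one-boundary subsurface of genus less than $g/3$. They also compute the commensurator of a normal subgroup containing an element with similarly small support. They conjecture that the first hypothesis is unnecessary, and that $g/3$ can be replaced by $g/2$ in the second. McLeay [Mc] extends their theorems to punctured surfaces, again under smallness hypotheses.
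- Agrawal, Aougab, Chandran, Loving, Oakley, Shapiro and Xiao [A+] treat the *$k$-curve graph* $\mathcal C_k(S)$, in which curves are adjacent if they meet at most $k$ times. For $k\ge2$ they require $|\chi(S)|\ge k+512$. This was a first step on Margalit's problem of allowing edges that do not represent disjointness [Ma2, Problem 7.4].

### New results

**Definition.** A *geometric graph* on $S$ is a nonempty connected graph $X$, with vertex set $V$, together with:

- an action of a finite-index subgroup $\Gamma\le \mathrm{Mod}^\pm(S)$ with finitely many orbits of edges;
- a $\Gamma$-equivariant finite-to-one map $\kappa$ from $V$ to the nonempty finite sets of curves.

This is essentially the class of graphs studied in [DKN]. Vertices may be curves, multicurves, markings or subsurfaces, for example. In these cases the orbit condition says that adjacent vertices have bounded intersection number. The edge relation is otherwise arbitrary.

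For sets of curves $P,Q$, write $d_S(P,Q)$ for the diameter of $P\cup Q$ in $\mathcal C(S)$. Our main theorem says that the reduction to the curve graph always exists.

**Theorem A.** *Let $X,X'$ be geometric graphs on $S$. There is a constant $D$ such that, for every isomorphism $\varphi\colon X\to X'$, there is a unique $\rho(\varphi)\in\mathrm{Aut}\,\mathcal C(S)$ with*
$$d_S\big(\kappa'(\varphi v),\ \rho(\varphi)\kappa(v)\big)\le D\qquad\text{for all }v\in V.$$
*In particular, $\rho\colon\mathrm{Aut}\,X\to\mathrm{Aut}\,\mathcal C(S)$ is a homomorphism extending the natural action of $\Gamma$.*

For graphs of multicurves we can say exactly what "sufficiently rich" means. For a curve $c$, let $X_c$ be the subgraph spanned by the vertices $v$ such that $\kappa(v)$ crosses $c$.

**Theorem B.** *Let $X$ be a geometric graph whose vertices are multicurves, with $\kappa(v)=v$.*

1. *If the vertices are single curves, then every automorphism of $X$ is induced by an automorphism of $\mathcal C(S)$.*
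2. *In general, this conclusion holds if and only if $X_c$ is connected for every curve $c$.*

The orbit condition cannot be dropped. If nonseparating curves are joined when their algebraic intersection number is $\pm1$, then homologous curves can be permuted freely.

**Corollary.** *For every $k\ge1$ and every $S$ with $\xi(S)\ge2$, the map $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,\mathcal C_k(S)$ is onto. It is injective, except for the hyperelliptic involutions of $S_{2,0}$ and $S_{1,2}$. The same holds for Schmutz Schaller's systolic graph.*

The last sentence settles the cases $S_{0,5},S_{1,2},S_{1,3}$ of the conjecture in [SS], which were left open in [A+].

**Theorem C.** *Let $S\ne S_{2,0},S_{1,2}$, and let $X$ be a connected complex of regions in $S$ without holes or corks. Then $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,X$ is an isomorphism.*

The terms are recalled in Section 6. For closed surfaces, having no holes or corks is equivalent to having no automorphism that exchanges two vertices and fixes the rest [BM, §2]. So Theorem C proves the Brendle–Margalit conjecture on complexes of regions [Ma2, Conjecture 7.5].

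Now let $S$ be closed and let $N\le\mathrm{Mod}^\pm(S)$. Following [BM], let $\hat g(N)$ be the least $k$ for which there are a pure element $f\in N$ and a connected subsurface $Q$ such that:

- one Nielsen–Thurston component of $f$ has non-peripheral support in $Q$, and the others have support disjoint from $Q$;
- $Q$ lies in a subsurface of genus $k$ with connected or empty boundary.

**Theorem D.** *Let $S$ be closed of genus $g\ge3$, and let $N\le\mathrm{Mod}^\pm(S)$ be normalized by $\mathrm{Mod}(S)$. Suppose there are disjoint connected essential subsurfaces $A,A'$, each supporting a nonabelian free subgroup of $N$, such that some component of $S\setminus(A\cup A')$ adjacent to both is not an annulus. Then every isomorphism between finite-index subgroups of $N$ is conjugation by a unique element of $\mathrm{Mod}^\pm(S)$.*

*The hypothesis holds whenever $g\ge 2\hat g(N)+1$. If in addition $N$ is normal in $\mathrm{Mod}^\pm(S)$, then the natural maps $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,N\to\mathrm{Comm}\,N$ are isomorphisms.*

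This proves [BM, Conjecture 1.5]. The previous bound was $g\ge3\hat g(N)+1$. The new bound is optimal: for even $g$, Clay, Mangahas and Margalit construct normal subgroups of $\mathrm{Mod}(S)$ with $\hat g\le g/2$ that are infinitely generated right-angled Artin groups [CMM, §1], and these have uncountably many automorphisms.

### Method

Rafi and Schleimer proved that $\mathcal C(S)$ is quasi-isometrically rigid [RS]. This gives Theorem A at once when $\kappa$ is a quasi-isometry. In general $\kappa$ is far from being one; see [Vo]. Our main task is to show that isomorphisms of geometric graphs nevertheless induce quasi-isometries of $\mathcal C(S)$. An analogous statement for quasi-isometries of hierarchically hyperbolic groups is proved by different means in [GHPS].

We pass to an ultrapower of $X$. There the part crossing a curve $c$ falls apart into uncountably many sheets, and twisting some sheets but not others gives new automorphisms. A commutator argument (Lemma 3.3) and a counting argument (Lemma 3.2) then show that if isomorphisms carry orbits of the twist about $c$ to bounded sets in $\mathcal C(S)$, they do the same for the whole stabilizer of $c$. This property spreads along the edges of the curve graph.

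Lemma 3.2 is inspired by the $\omega$-stability theorem of Disarlo, Koberda and de la Nuez González [DKN], which builds on [BPZ]. We use no results from model theory.

## 2. Preliminaries

### Conventions

If $S$ is $S_{2,0}$ or $S_{1,2}$, shrink $\Gamma$ to be torsion-free. The hyperelliptic quotient then identifies $\mathcal C(S)$ with the curve graph of $S_{0,6}$ or $S_{0,5}$, and $\Gamma$ with a finite-index subgroup of the corresponding mapping class group [Lu]. So in proving Theorems A and B we may assume that $\mathrm{Aut}\,\mathcal C(S)=\mathrm{Mod}^\pm(S)$. In Sections 2–5 we also shrink $\Gamma$ so that it preserves orientation and fixes each puncture.

A *domain* is either the annulus about a curve, or a component of complexity at least 1 of the complement of a possibly empty multicurve. Annuli have complexity 0 and are identified with their cores. A domain is *proper* if it is not $S$. We write $\partial U$ for the set of boundary curves of $U$; for an annulus this is the core.

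Let $M_U$ be the group generated by the twists about curves in $U$ or $\partial U$, and put $\Gamma_U=\Gamma\cap M_U$. These groups are finitely generated, and $\Gamma_S=\Gamma$.

Write $W\preceq U$ if $W=U$, or if $U$ is non-annular and $W$ lies in $U$ or is an annulus about a curve of $\partial U$. Then $\Gamma_W\le\Gamma_U$. If also $W\ne U$, we write $W\prec U$; in this case $W$ has smaller complexity than $U$.

A curve *cuts* $U$ if it cannot be isotoped off $U$. A curve that does not cut $U$ is fixed by $M_U$. A set of curves cuts $U$ if one of its members does. For two such sets, $d_U$ denotes the diameter of the union of their subsurface projections. It is equivariant and satisfies the triangle inequality. We use the following standard facts [MM2, §2].

**(P1)** If curves $a,b$ cut $U$, then $d_U(a,b)$ is bounded in terms of $i(a,b)$, independently of $U$.

**(P2)** If $a$ crosses $c$, then $d_c(a,T_c^na)\to\infty$ as $|n|\to\infty$.

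**(P3)** For each $r$ there is $r'$ with the following property. If $U$ is proper, $P$ is a set of curves of $d_S$-diameter at most $r$, and $d_S(P,\partial U)\ge r'$, then every curve of $P$ cuts $U$ and $P$ has $d_U$-diameter at most $r'$.

For (P3), join the curves of $P$ by geodesics and apply (P1) along them.

We apply these terms to vertices through $\kappa$. In particular, **a set of vertices is called bounded if it has finite $d_S$-diameter**. Since $X$ has finitely many orbits of edges, (P1) bounds $d_U(u,v)$ uniformly for adjacent vertices $u,v$ that cut $U$.

### Quoted theorems

**(R1)** Every quasi-isometry of $\mathcal C(S)$ is at bounded distance from a unique automorphism [RS, Theorem 7.1 and Corollary 1.1].

The bound depends only on the quasi-isometry constants. Indeed, $\mathcal C(S)$ is hyperbolic [MM1]. A quasi-isometry that fixes the Gromov boundary moves the centres of ideal triangles by an amount controlled by its constants, and these centres are coarsely dense.

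**(R2)** The complement of any ball in $\mathcal C(S)$ is connected [RS, Proposition 4.1 and the remark after it].

**(R3)** For $S\ne S_{1,2}$, every quasi-isometry of $\mathrm{Mod}^\pm(S)$ is at bounded distance from a left multiplication, with a bound depending only on its constants [BKMM, Theorem 1.1].

**(R4)** A subgroup of $\mathrm{Mod}^\pm(S)$ with bounded orbits in $\mathcal C(S)$ has a finite orbit of curves. Indeed, it contains no pseudo-Anosov element [MM1], so it is finite or reducible [Iv1].

### Two lemmas

Fix a finite filling set of curves $\mu$. For a domain $U$, put
$$E_U(n)=\{\gamma\in\Gamma_U: d_U(\mu,\gamma\mu)\le n\}.$$

**Lemma 2.1.** *The set $E_U(n)$ lies in a finite union of sets $\Gamma_{U_1}\cdots\Gamma_{U_k}s$ with $k\ge0$, $U_i\prec U$ and $s\in\Gamma_U$.*

*Proof.* If $U$ is an annulus, then $E_U(n)$ is finite by (P2).

Otherwise $\Gamma_U$ acts on the connected graph $\mathcal C(U)$ with finitely many orbits of edges. (In complexity 1 this is the Farey graph.) Choose representatives $c_1,\dots,c_m$ of the vertex orbits. Choose a finite set $F\subset\Gamma_U$ such that each oriented edge is a translate of some $(c_i,fc_j)$ with $f\in F$.

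If $\gamma c_i$ is adjacent to $\gamma'c_j$, then $\gamma^{-1}\gamma'\in\mathrm{Stab}(c_i)\,F\,\mathrm{Stab}(c_j)$. For $\gamma\in E_U(n)$, the vertices $c_1$ and $\gamma c_1$ are joined by a path of bounded length. So $E_U(n)$ lies in a finite union of finite products of the sets $F$ and $\mathrm{Stab}(c_i)$.

The group $\mathrm{Stab}(c_i)\le\Gamma_U$ contains, with finite index, the product of the commuting groups $\Gamma_W$, where $W$ runs over the annuli about $c_i$ and $\partial U$ and the non-pants components of $U\setminus c_i$. Finally, move the individual group elements to the right using $s\Gamma_W=\Gamma_{sW}s$. ∎

There are finitely many orbits of vertices, so the case $U=S$ gives the following.

**(★)** Every bounded subset of $V$ lies in a finite union of sets $\Gamma_{U_1}\cdots\Gamma_{U_k}v$, with each $U_i$ proper and $v\in V$. For each $r$, a single such union contains a $\Gamma$-translate of every subset of diameter at most $r$.

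Conversely, if $U$ is proper then $\Gamma_U$ fixes a curve, so $\Gamma_UY$ is bounded whenever $Y$ is.

**Lemma 2.2.** *If $Q\subset V$ is bounded, then $X\setminus Q$ has a component whose complement in $V$ is bounded.*

*Proof.* Let $U$ be proper and $v\in V$. Join $v$ by paths to its images under a finite generating set of $\Gamma_U$, and take all $\Gamma_U$-translates of these paths. This gives a bounded connected subgraph $K_U$ containing $\Gamma_Uv$. If $K$ is any bounded connected subgraph containing $v$, then so is $K_U\cup\Gamma_UK$.

By induction, each set $\Gamma_{U_1}\cdots\Gamma_{U_k}v$ lies in a bounded connected subgraph. By (★), for each $r$ there is therefore an $r'$ such that any two vertices with $d_S(u,v)\le r$ are joined by a path of $d_S$-diameter at most $r'$.

Now let $u,v$ lie outside a large ball of $\mathcal C(S)$ with a fixed centre. By (R2), join a curve of $\kappa(u)$ to a curve of $\kappa(v)$ outside this ball. Replace each curve of the path by a vertex of $X$ at uniformly bounded $d_S$-distance, and join consecutive vertices as above. If the ball is large enough, the resulting path from $u$ to $v$ avoids $Q$. ∎

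This component is unique, and we call it the *big component*. The vertices outside $X_c$ form a bounded set. We write $B_c$ for the big component of $X_c$. It is invariant under $\mathrm{Stab}_\Gamma(c)$.

## 3. Partial twists of an ultrapower

### Sheets and moves

For a proper domain $U$, let $\Lambda_U\le\Gamma_U$ be the subgroup fixing every vertex that does not cut $U$. It has finite index in $\Gamma_U$. Indeed, the $\Gamma_U$-orbit of such a vertex lies in a fibre of $\kappa$, the fibres have bounded size, and a finitely generated group has only finitely many subgroups of a given index.

Let $\nu_U$ consist of $\partial U$ together with a finite filling set of curves in each non-pants component of $S\setminus\partial U$ other than $U$. The group $\Gamma_U$ fixes $\nu_U$. If $\nu_U$ does not cut a domain $W$, then $W\preceq U$.

Consider the $\Gamma$-set
$$\Omega=V\ \sqcup\ \Gamma\ \sqcup\bigsqcup_{U\text{ proper}}\Gamma/\Gamma_U,$$
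and extend $\kappa$ by $\kappa(\gamma)=\gamma\mu$ and $\kappa(\gamma\Gamma_U)=\gamma\nu_U$. Then **$\Lambda_W$ fixes every element of $\Omega$ that does not cut $W$**. For vertices this is the definition. Every element of $\Gamma$ cuts $W$. If a coset $\gamma\Gamma_U$ does not cut $W$, then $W\preceq\gamma U$, so $\Gamma_W\le\gamma\Gamma_U\gamma^{-1}$.

Fix a nonprincipal ultrafilter on $\mathbb N$. For a set $A$, let $A^*\supset A$ be the set of sequences in $A$ modulo equality almost everywhere. Operations are performed termwise, and a relation holds if it holds almost everywhere. We obtain a graph $X^*$ with an action of the group $\Gamma^*$. Let $\Omega^*$ be the disjoint union of the ultrapowers of the pieces of $\Omega$. Every element of $\Omega^*$ is a $\Gamma^*$-translate of an element of $\Omega$, and every edge of $X^*$ is a $\Gamma^*$-translate of an edge of $X$.

An *ultradomain* is an element $W$ of the ultrapower of the set of proper domains. We can write $W=\gamma U$, with $\gamma\in\Gamma^*$ and $U$ an ordinary proper domain. Put $\Gamma_W=\gamma\Gamma_U^*\gamma^{-1}$ and $\Lambda_W=\gamma\Lambda_U^*\gamma^{-1}$. The index $[\Gamma_W:\Lambda_W]$ is finite.

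Call two elements $p,q\in\Omega^*$ that cut $W$ equivalent if $d_W(p,q)$ is finite, meaning bounded almost everywhere by an ordinary integer. The equivalence classes are the *$W$-sheets*. They are permuted by $\Gamma_W$. Adjacent vertices of $X^*$ that both cut $W$ lie in the same sheet.

Given a $W$-sheet $H$ and $h\in\Lambda_W$, define a permutation of $\Omega^*$ as follows. It acts as $h$ on $H$, as $h^{-1}$ on $hH$ if $hH\neq H$, and as the identity elsewhere. We call such a permutation a *move*. The inverse of a move is a move.

**Lemma 3.1.** *Every product $\sigma$ of moves satisfies*
$$\sigma(\gamma p)=\sigma(\gamma)\,p\qquad(\gamma\in\Gamma^*,\ p\in\Omega).$$
*Hence $\sigma$ acts as an automorphism of $X^*$, and it maps the subset $\gamma\Gamma_U^*\subset\Gamma^*$ onto $\sigma(\gamma)\Gamma_U^*$.*

*Proof.* It suffices to treat one move, with ultradomain $W$. The intersection numbers between $\kappa(\gamma)$ and $\kappa(\gamma p)$ are those between $\mu$ and $\kappa(p)$. So if $\gamma p$ cuts $W$, then by (P1) it lies in the sheet of $\gamma$, and $\sigma$ acts on both by the same group element. If $\gamma p$ does not cut $W$, then it is fixed by $\sigma$ and by $\Lambda_W$, while $\sigma(\gamma)\in\Lambda_W\gamma$. The formula follows in both cases.

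For the last two assertions, apply the formula to the endpoints of an edge of $X$, and to the point $\Gamma_U\in\Gamma/\Gamma_U$. ∎

### Counting orbits

**Lemma 3.2.** *For each $r$ there is $R$ with the following property. Let $Y,Z\subset V$ be nonempty sets of diameter at most $r$ with $d_S(Y,Z)\ge R$. Then $Y^*$ meets only countably many orbits of the group of automorphisms of $X^*$ that fix $Z^*$ pointwise.*

*Proof.* After translating both sets, we may assume by (★) that $Y$ lies in a finite union of sets $\Gamma_{U_1}\cdots\Gamma_{U_k}v$ that depends only on $r$.

Let $\Sigma$ be the group generated by the moves that fix $Z^*$ pointwise. Call a subset of $\Omega^*$ *small* if it meets only countably many $\Sigma$-orbits. Countable unions of small sets are small. Lemma 3.1 gives two further rules for a small set $P\subset\Gamma^*$.

(a) For $p\in\Omega$, the set $Pp$ is small.

(b) If $\gamma\Gamma_U^*\subset\Gamma^*$ is small for every $\gamma\in P$, then $P\Gamma_U^*\subset\Gamma^*$ is small.

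To see (b), choose a countable set $P_0\subset P$ meeting every orbit that meets $P$. Then every orbit meeting $P\Gamma_U^*$ also meets $P_0\Gamma_U^*$.

Call an ultradomain $W$ *free* if, for every $W'\preceq W$, the set $Z^*$ lies in a single $W'$-sheet.

**Claim.** If $W=\gamma U$ is free, then the subset $\gamma\Gamma_U^*=\Gamma_W\gamma$ of $\Gamma^*$ is small.

We use induction on the complexity of $U$. Let $H$ be the $W$-sheet containing $Z^*$.

Suppose that $\eta$ and $h\eta$, with $h\in\Lambda_W$, lie in $\Gamma_W\gamma\setminus H$. The move defined by $h$ and the sheet of $\eta$ belongs to $\Sigma$ and carries $\eta$ to $h\eta$. So $\Gamma_W\gamma\setminus H$ meets at most $[\Gamma_W:\Lambda_W]$ orbits.

It remains to treat $\Gamma_W\gamma\cap H$. If this set is nonempty, choose an element $\gamma'$ of it. By the definition of a sheet,
$$\Gamma_W\gamma\cap H\subset\bigcup_{n\in\mathbb N}\gamma'E_U(n)^*.$$
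By Lemma 2.1, the right side lies in a countable union of sets $\gamma'\Gamma_{U'_1}^*\cdots\Gamma_{U'_l}^*s$ with $U'_j\prec U$. For each $\eta\in\gamma'\Gamma_U^*$ we have $\eta U'_j\prec W$, so $\eta U'_j$ is free and $\eta\Gamma_{U'_j}^*$ is small by induction. Rules (b) and (a) now show that each of these product sets is small. When $U$ is an annulus we have $l=0$, so no induction hypothesis is needed. This proves the claim.

Return to the sets $\Gamma_{U_1}\cdots\Gamma_{U_k}v$ covering $Y$. The boundaries of the domains $\gamma U_j$ with $\gamma\in\Gamma_{U_1}\cdots\Gamma_{U_{j-1}}$ lie in a bounded subset of $\mathcal C(S)$ depending only on $r$. The same holds for all domains $\preceq\gamma U_j$. By (P3), if $R$ is large enough, then $\gamma U_j$ is free for every $\gamma\in\Gamma_{U_1}^*\cdots\Gamma_{U_{j-1}}^*$. The claim and rules (b) and (a) show that $Y^*$ is small. ∎

### A commutator argument

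Fix a curve $c$ and a generator $T$ of the infinite cyclic group $\Lambda_c$. For a vertex $x\in X_c$ and $N\in\mathbb Z^*$, let $H_N$ be the $c$-sheet of $T^Nx$. It does not depend on $x$. By (P2), $H_N=H_M$ if and only if $N-M\in\mathbb Z$.

**Lemma 3.3.** *Let $x,z$ lie in the same component of $X_c$. If an automorphism $\sigma$ of $X^*$ fixes $T^Nx$ for all $N\in\mathbb Z^*$, then $\sigma(T^Nz)\in H_N$ for all $N\in\mathbb Z^*$.*

Here $\sigma$ is an arbitrary graph automorphism. It is not assumed to respect sheets.

*Proof.* Choose a path $x=x_0,\dots,x_L=z$ in $X_c$, and write $x_i^N=T^Nx_i$. Let $\mathcal G$ be the group of automorphisms of $X^*$ that fix $x_0^N$ for all $N$ outside finitely many cosets of $\mathbb Z$. We prove the following statement by induction on $i$.

$(\ast_i)$ If $\sigma\in\mathcal G$ and $N\in\mathbb Z^*$ satisfy $\sigma x_0^N=x_0^N$, then $\sigma x_i^N\in H_N$.

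The case $i=0$ is trivial. Assume $(\ast_i)$, and suppose that $\sigma\in\mathcal G$ fixes $x_0^N$ but $y=\sigma x_{i+1}^N\notin H_N$.

The group $\mathbb Z^*/\mathbb Z$ is infinite, so we can choose $M$ with
$$H_M\ne H_N,\qquad y\notin H_M,\qquad \sigma x_0^M=x_0^M.$$
Let $\tau$ be the move defined by $H_N$ and $T^{M-N}$. It lies in $\mathcal G$, it exchanges $x_j^N$ and $x_j^M$ for every $j$, and it fixes $y$. Put $\sigma'=\tau\sigma^{-1}\tau\sigma\in\mathcal G$. Then
$$\sigma'x_0^N=\tau\sigma^{-1}x_0^M=x_0^N,\qquad \sigma'x_{i+1}^N=\tau\sigma^{-1}y=x_{i+1}^M\in H_M.$$
By $(\ast_i)$, we have $\sigma'x_i^N\in H_N$. So the adjacent vertices $\sigma'x_i^N$ and $\sigma'x_{i+1}^N$ lie in different sheets, which is impossible. This proves $(\ast_{i+1})$, and $(\ast_L)$ gives the lemma. ∎

**Proposition 3.4.** *Let $X,X'$ be geometric graphs. For each $r$ there is $R$ with the following property. Let $\varphi\colon X\to X'$ be an isomorphism, let $c$ be a curve, and let $x,z\in B_c$. If $\varphi(\Lambda_cx)$ and $\varphi(\Lambda_cz)$ have $d_S$-diameter at most $r$, then $d_S(\varphi x,\varphi z)<R$.*

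*Proof.* Take $R$ from Lemma 3.2 applied to $X'$. Suppose that $d_S(\varphi x,\varphi z)\ge R$, and put $Z=\varphi(\Lambda_cx)$ and $Y=\varphi(\Lambda_cz)$. Extend $\varphi$ termwise to the ultrapowers.

The group $\mathbb Z^*/\mathbb Z$ is uncountable, since the sequences $(\lfloor tn\rfloor)_n$ for $t\in\mathbb R$ give distinct elements. So Lemma 3.2 gives $N,M$ with $N-M\notin\mathbb Z$, and an automorphism $\sigma$ of $(X')^*$ that fixes $Z^*$ pointwise and carries $\varphi(T^Nz)$ to $\varphi(T^Mz)$. Then $\varphi^{-1}\sigma\varphi$ contradicts Lemma 3.3. ∎

## 4. Proof of Theorem A

We may assume that $X$ and $X'$ are isomorphic and that the same group $\Gamma$ acts on both.

If every vertex of $X$ crosses every curve, then vertex stabilizers are finite, so $X$ is locally finite. Otherwise, for some curve $c$, an edge joins a vertex $u\notin X_c$ to a vertex $v\in X_c$. Then $u$ has the infinitely many neighbours $\Lambda_cv$. So $X$ and $X'$ fall under the same one of the following two cases.

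**Case 1: every vertex crosses every curve.** Then $\Gamma$ acts properly and cocompactly on both graphs. Through the orbit maps, the isomorphisms $X\to X'$ induce quasi-isometries of $\mathrm{Mod}^\pm(S)$ with uniform constants. Apply (R3) and project to $\mathcal C(S)$.

**Case 2: some vertex does not cross some curve $c_0$.** Define
$$\Delta(u,v)=\sup_\varphi\, d_S(\varphi u,\varphi v)\qquad(u,v\in V),$$
where $\varphi$ runs over all isomorphisms $X\to X'$. This is finite, because $X$ is connected and adjacent vertices of $X'$ have uniformly bounded $d_S$-distance. The function $\Delta$ is $\Gamma$-invariant and satisfies the triangle inequality. Call a subgroup of $\Gamma$ *$\Delta$-bounded* if one, and hence each, of its orbits in $V$ has finite $\Delta$-diameter.

We claim that if $\Lambda_c$ is $\Delta$-bounded, then so is $\mathrm{Stab}_\Gamma(c)$. Take $x\in B_c$, and let $r$ be the $\Delta$-diameter of $\Lambda_cx$. For $h\in\mathrm{Stab}_\Gamma(c)$ we have $hx\in B_c$, and the set $\Lambda_chx=h\Lambda_cx$ also has $\Delta$-diameter $r$. Proposition 3.4 gives $\Delta(x,hx)\le R$, with $R$ independent of $h$. This proves the claim.

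The group $\Lambda_{c_0}$ fixes a vertex, so it is $\Delta$-bounded. If $c'$ is disjoint from $c$, then $\Lambda_{c'}\le\mathrm{Stab}_\Gamma(c)$. Since $\mathcal C(S)$ is connected, the claim shows that every curve stabilizer is $\Delta$-bounded. Hence so is $\Gamma_U$ for every proper domain $U$.

By the triangle inequality, each set $\Gamma_{U_1}\cdots\Gamma_{U_k}v$ in (★) has finite $\Delta$-diameter. So for each $r$ there is $r'$ such that
$$d_S(u,v)\le r\quad\Longrightarrow\quad d_S(\varphi u,\varphi v)\le r'\ \text{ for all }\varphi.$$

The set $\kappa(V)$ is coarsely dense in the connected graph $\mathcal C(S)$. So each $\varphi$ induces a coarsely Lipschitz self-map of $\mathcal C(S)$, with constants independent of $\varphi$. The same argument applies to $\varphi^{-1}$, which induces a coarse inverse. These maps are therefore quasi-isometries with uniform constants, and (R1) provides $\rho(\varphi)$ and $D$.

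In both cases uniqueness follows from (R1), and uniqueness implies that $\rho$ is a homomorphism extending the action of $\Gamma$. ∎

## 5. Graphs of curves and multicurves

Let $G=\mathrm{Aut}\,X$, and let $G_v$ be the stabilizer of a vertex $v$. Define $m(v)$ to be the set of curves whose $\rho(G_v)$-orbit is finite.

**Lemma 5.1.** *The set $m(v)$ is nonempty, and $m(\varphi v)=\rho(\varphi)m(v)$ for $\varphi\in G$. If $\kappa(v)$ is a multicurve, then $m(v)\subset\kappa(v)$.*

*Proof.* By Theorem A, the group $\rho(G_v)$ moves $\kappa(v)$ by at most $D$. So $m(v)$ is nonempty by (R4). Equivariance is clear.

If $\kappa(v)$ is a multicurve, then any curve not in $\kappa(v)$ crosses some curve $c$ that $\kappa(v)$ does not cross. It therefore has an infinite orbit under $\Lambda_c$, which fixes $v$. ∎

*Proof of Theorem B(1).* Lemma 5.1 gives $m(v)=\{v\}$. Hence $\varphi v=\rho(\varphi)v$. ∎

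**Proposition 5.2.** *In any geometric graph, $\varphi(B_c)=B_{\rho(\varphi)c}$ for every $\varphi\in G$ and every curve $c$.*

*Proof.* Let $J_c$ be the set of vertices $v$ such that $\rho(G_v)$ contains a nontrivial power of $T_c$. Then $\varphi J_c=J_{\rho(\varphi)c}$, and $J_c$ contains every vertex outside $X_c$.

The set $J_c$ is bounded. Indeed, if $T\in\rho(G_v)$ is a nontrivial power of $T_c$, then $\bigcup_nT^n\kappa(v)$ has $d_S$-diameter at most $2D$. By (P2) and (P3), this bounds $d_S(v,c)$.

Let $B'_c\subset B_c$ be the big component of $X\setminus J_c$. Then $\varphi B'_c=B'_{\rho(\varphi)c}$, so it suffices to show that $B'_c=B_c$.

If not, some vertex $v\in J_c\cap X_c$ has a neighbour in $B'_c$. Choose $\psi\in G_v$ such that $T=\rho(\psi)$ is a nontrivial power of $T_c$. Since $Tc=c$, the automorphism $\psi$ preserves $B'_c$. Choose a path that starts at $v$, then stays in $B'_c$, and ends at a vertex $z$ very far from $c$.

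The images of this path under the powers of $\psi$ all start at $v$ and lie in $X_c$. By (P1), $d_c(v,\psi^nz)$ is bounded independently of $n$. The set $\kappa(\psi^nz)\cup T^n\kappa(z)$ has $d_S$-diameter at most $D$ and is far from $c$, so its $d_c$-diameter is bounded by (P3). Thus $d_c(\kappa(v),T^n\kappa(z))$ is bounded, contradicting (P2). ∎

*Proof of Theorem B(2).* Suppose that every $X_c$ is connected, so that $X_c=B_c$. By Proposition 5.2, the multicurves $\varphi v$ and $\rho(\varphi)v$ cross exactly the same curves. They are therefore equal.

Conversely, suppose that $X_c\ne B_c$, and let $T$ generate $\Lambda_c$. Let $\varphi$ act as $T$ on $X_c\setminus B_c$ and as the identity elsewhere. This is an automorphism, because $T$ preserves $X_c\setminus B_c$ and fixes every vertex outside $X_c$. It is nontrivial by (P2). It is the identity outside a bounded set, so by the uniqueness in (R1) it is not induced by an automorphism of $\mathcal C(S)$. ∎

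*Proof of the Corollary.* The graph $\mathcal C_k(S)$ is geometric.

The vertices of the systolic graph are the nonseparating curves and the curves bounding twice-punctured discs. Two vertices are adjacent if they meet at most once, or at most twice when one is separating. The standard generators of $\mathrm{Mod}(S)$ move a suitable vertex (nonseparating if $g\ge1$) to itself or to a neighbour. For $g\geq 1$, every separating vertex has a nonseparating neighbour. So this graph is connected, and it too is geometric.

Theorem B(1) now gives the result, except for surjectivity when $S=S_{1,2}$. In that case the image of $\mathrm{Mod}^\pm(S)$ in $\mathrm{Aut}\,\mathcal C(S)=\mathrm{Mod}^\pm(S_{0,5})$ is the stabilizer of a puncture $p$, which has prime index. So it suffices to find an element of $\mathrm{Mod}^\pm(S_{0,5})$ that does not preserve adjacency.

Each curve of $S_{0,5}$ encloses two punctures, and it corresponds to a separating curve of $S_{1,2}$ exactly when one of them is $p$. Two curves meeting $2k$ times in $S_{0,5}$ correspond to curves meeting $k$, $2k$ or $4k$ times in $S_{1,2}$, according as neither, one or both enclose $p$. Start with a pair in which neither encloses $p$, and move it so that one does. This destroys an edge of $\mathcal C_k(S)$. When $k=1$ we can make both enclose $p$, which destroys an edge of the systolic graph. ∎

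## 6. Complexes of regions

A *region* is an isotopy class of connected proper subsurfaces bounded by essential curves. Annuli and pairs of pants are allowed. A *complex of regions* has a $\mathrm{Mod}^\pm(S)$-invariant set of regions as its vertices, and its edges join distinct disjoint regions. It is a flag complex, so we work with its 1-skeleton. We recall two definitions from [BM].

- A *hole* is a complementary region of a vertex that contains no representative of a vertex.
- A *cork* is an annular vertex with a complementary region $R$ such that $R$ is a vertex, but no proper non-peripheral subsurface of $R$ is a vertex.

*Proof of Theorem C.* The graph $X$ is geometric, with $\kappa(u)=\partial u$. Since $\rho$ restricts to the identity on $\mathrm{Mod}^\pm(S)$, it suffices to show that $\ker\rho$ is trivial.

**Step 1: $m(u)=\partial u$ for every vertex $u$.** For annuli this is Lemma 5.1, so assume that $u$ is not an annulus.

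Let $L$ be the union of the sets $m(w)$ over the neighbours $w$ of $u$. All curves of $L$ are disjoint from $u$. Let $\partial L$ be the set of curves $d$ such that $d$ crosses no curve of $L$, while every curve crossing $d$ crosses a curve of $L$. No two curves of $\partial L$ cross, so $\partial L$ is finite. It is $\rho(G_u)$-invariant, so $\partial L\subset m(u)$.

Let $Q$ be a complementary region of $u$. It is not a hole, so by Lemma 5.1 it contains a curve $b\in L$. If $b$ is peripheral in $Q$, then $b\in\partial L$. Otherwise $L$ contains the $M_Q$-orbit of $b$, which fills $Q$, and so $\partial Q\subset\partial L$. In either case $m(u)$ contains a curve of $\partial Q$.

The stabilizer of $u$ in $\mathrm{Mod}(S)$ can carry any curve of $\partial Q$ to any other: realize the same permutation of these circles on $u$ and on $Q$. Hence $\partial Q\subset m(u)$. This holds for every $Q$, which proves Step 1.

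**Step 2: $\ker\rho$ is trivial.** Let $\varphi\in\ker\rho$. By Step 1, $\partial(\varphi w)=\partial w$ for every vertex $w$. Suppose that $u'=\varphi u\ne u$. The two regions are not both annuli. Replacing $\varphi$ by its inverse if necessary, assume that $u'$ is not an annulus. Since $\partial u'=\partial u$, the region $u'$ is a complementary region of $u$.

Any vertex $w\subset u'$ is adjacent or equal to $u$. So $\varphi w$ is adjacent or equal to $u'$, and it has the same boundary as $w$. This forces $\partial w\subset\partial u'$. Thus no proper non-peripheral subsurface of $u'$ is a vertex.

If $u$ were an annulus, it would be a cork. So $u$ and $u'$ are non-annular and complementary, and by symmetry neither contains a proper non-peripheral vertex. Since $X$ is connected and infinite, one of them has a further neighbour. This neighbour must be an annulus $a$ about a curve of $\partial u$.

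If $\partial u$ is a single curve, then $a$ is a cork, a contradiction. Otherwise $a$ is nonseparating, so every nonseparating annulus is a vertex. As $S\ne S_{2,0},S_{1,2}$, one of $u,u'$ is not a pair of pants. That region contains a non-peripheral curve that is nonseparating in $S$, again a contradiction. ∎

## 7. Normal subgroups

Let $S$ be closed of genus $g\ge3$, and let $N\le\mathrm{Mod}^\pm(S)$ be normalized by $\mathrm{Mod}(S)$. Let $N_0$ be the intersection of $N$ with the level 3 subgroup of $\mathrm{Mod}(S)$. As in [BM], we encode subsurfaces by nonabelian subgroups, and we make use of multicurves that divide $S$ into two connected pieces.

### A graph determined by the abstract group

Call a non-annular domain $U$ *active* if $N\cap M_U$ contains a nonabelian free group. Activity is $\mathrm{Mod}(S)$-invariant and passes to larger domains.

We use Ivanov's structure theory [Iv1]. For each subgroup $B$ of the level 3 group there is a possibly empty multicurve such that $B$ preserves each of its curves, their sides, and each complementary component. The group induced on each component is torsion-free. It is trivial, or cyclic and generated by a pseudo-Anosov element, or it contains two independent pseudo-Anosov elements.

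Let $Y(B)$ be the set of components of the last kind. This set is canonical and does not change on passing to a finite-index subgroup. We also use the standard fact that if a group of mapping classes contains independent pseudo-Anosov elements, then so does each of its infinite normal subgroups. In particular, $Y(N_0\cap M_U)=\{U\}$ for every active $U$.

**Lemma 7.1.**

1. *If $f\in N\cap\mathrm{Mod}(S)$ preserves a non-annular domain $U$ and induces an infinite-order mapping class of $U$, then $U$ is active.*
2. *A subgroup $B\le N_0$ is nonabelian if and only if $Y(B)\ne\emptyset$. The members of $Y(B)$ are active.*
3. *For $B,B'\le N_0$, the groups $[B,B]$ and $[B',B']$ commute if and only if every member of $Y(B)$ is disjoint from every member of $Y(B')$.*

*Proof.* (1) The commutators $[f,h]$ with $h\in M_U$ lie in $N\cap M_U$. They induce infinitely many mapping classes of $U$, since an infinite-order class has a centralizer of infinite index. So $N\cap M_U$ induces an infinite normal subgroup of $\mathrm{PMod}(U)$. This contains a nonabelian free group, which lifts to $N\cap M_U$.

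(2) Each element of $B$ is a commuting product of twists about the multicurve and elements of the groups $M_U$, one for each non-pants component $U$. For $U\notin Y(B)$, the factors in $M_U$ lie in a central extension of a cyclic group, so they commute with each other. Hence
$$[B,B]\le\prod_{U\in Y(B)}M_U .$$
On the other hand, $[B,B]$ induces independent pseudo-Anosov elements on each $U\in Y(B)$. Together with (1), this proves (2).

(3) Disjointness implies commutation by the displayed inclusion. Conversely, suppose that the groups commute, and let $U\in Y(B)$ and $U'\in Y(B')$. Choose $f\in[B',B']$ that is pseudo-Anosov on $U'$. It commutes with elements that are independent pseudo-Anosov elements on $U$. So it preserves $U$ and induces a finite-order class there. A power of $f$ therefore fixes every curve in $U$, and no such curve can cut $U'$. Hence $U$ and $U'$ are disjoint. ∎

A *system* is a nonempty set of pairwise disjoint active domains. Write $Z\le Z'$ if each member of $Z$ lies in a member of $Z'$. Let $Z^\perp$ be the set of active components of the complement of $Z$. A system $Z'$ is disjoint from $Z$ exactly when $Z'\le Z^\perp$. Consequently $Z^{\perp\perp\perp}=Z^\perp$ whenever $Z^\perp\ne\emptyset$.

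Let $X_N$ be the graph whose vertices are the systems of the form $Z^\perp$, with edges between disjoint systems. The group $\mathrm{Mod}(S)$ acts on it with finitely many orbits of edges. So any $\mathrm{Mod}(S)$-invariant component of $X_N$ is a geometric graph, with $\kappa(Z)=\partial Z$.

**Lemma 7.2.** *An isomorphism $\alpha\colon N_1\to N_2$ between finite-index subgroups of $N_0$ induces an automorphism $\varphi$ of $X_N$ with $\varphi(nv)=\alpha(n)\varphi(v)$ for $n\in N_1$.*

*Proof.* For nonabelian subgroups $B,B'\le N_i$, write $B\perp B'$ if their commutator subgroups commute. Every system $Z$ equals $Y(B)$ for such a subgroup, namely $B=\prod_{U\in Z}(N_i\cap M_U)$.

By Lemma 7.1, the map $Z\mapsto\{B: Y(B)\le Z\}$ is a bijection from the vertices of $X_N$ to the nonempty sets of the form $\{B:B\perp B'\}$. Two vertices are adjacent exactly when every member of one set is $\perp$ to every member of the other. This description uses only the abstract group $N_i$, and it is compatible with conjugation. ∎

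### The components of $X_N$

Call a region $R$ a *half* if its complement $R^c$ is connected and both $R$ and $R^c$ are active. Then $\{R\}$ and $\{R^c\}$ are adjacent vertices of $X_N$, which we denote simply by $R$ and $R^c$.

For disjoint active domains $A,A'$, let $H(A,A')$ be the complementary region of $A$ containing $A'$. Its complement is connected and contains $A$, so it is a half.

The next two lemmas prove connectivity by means of a generating set, in the manner of Putman [Pu].

**Lemma 7.3.** *Let $R$ be a half. Let $R^+$ be obtained by attaching to $R$ a band in $R^c$ that joins two different boundary circles. Then the stabilizers of $R$ and $R^+$ generate $\mathrm{Mod}(S)$.*

*Proof.* By change of coordinates, the stabilizer of $R$ acts transitively on such bands. So the group generated contains the twist about any curve that is disjoint from $\partial R$, or that meets $\partial R$ in exactly two points lying on different circles. We find a generating set of such twists.

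Write $S=\Pi^+\cup\Pi^-$ as the double of a planar disc $\Pi$ with $g$ holes in a horizontal row. Lickorish's generators [FM, Chapter 4] are the twists about the following curves:

- the boundaries of the holes;
- the doubles of vertical arcs, one from each hole to the outer boundary;
- the doubles of the horizontal arcs between consecutive holes.

Let $R$ have genus $h$ and $b\ge2$ boundary circles. Cut $\Pi$ along two vertical segments into pieces $\Pi_1,\Pi_2,\Pi_3$ with $h$, $b-1$ and $g-h-b+1$ holes. By change of coordinates, we may take
$$R=\Pi_1^+\cup\Pi_1^-\cup\Pi_2^+ .$$
The boundary of $R$ consists of the hole boundaries of $\Pi_2$ and one further circle $d$. The circle $d$ is made of the two outer arcs of $\Pi_2$, the copy of the first segment in $\Pi^-$, and the copy of the second in $\Pi^+$.

The double of an arc between two holes of $\Pi_2$ meets $\partial R$ once on each of those hole boundaries. The double of an arc with exactly one end on a hole of $\Pi_2$ meets $\partial R$ once on that hole boundary and once on $d$. All the other Lickorish curves can be made disjoint from $\partial R$. ∎

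**Lemma 7.4.** *If $R_1\subsetneq R$ are non-isotopic halves, then they lie in a $\mathrm{Mod}(S)$-invariant component of $X_N$.*

*Proof.* Place $R_1$ in the interior of $R$. Some component $Q$ of $R\setminus R_1$ is not an annulus. It meets both $\partial R_1$ and $\partial R$, because $R$ and $R_1^c$ are connected.

There is an arc in $Q$, with endpoints on $\partial R_1$, that does not separate $R_1^c$. If $Q$ has two boundary circles on $\partial R_1$, join them. If $Q$ has positive genus, take a nonseparating arc of $Q$. In the remaining case $Q$ has at least two boundary circles on $\partial R$, and we take an arc separating two of them in $Q$; this works because $R^c$ is connected.

Attaching a band along this arc gives a half $R_2$ with $R_1\subset R_2\subset R$. The vertices $R_1,R_2,R$ are all adjacent to $R^c$. So they lie in one component, together with $R_1^c$ and $R_2^c$.

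If the band joins different boundary circles of $R_1$, apply Lemma 7.3 to $R_1\subset R_2$. Otherwise the band splits one boundary circle into two. Then $R_1^c$ is obtained from $R_2^c$ by attaching a band joining these two circles, and we apply Lemma 7.3 to $R_2^c\subset R_1^c$. In either case $\mathrm{Mod}(S)$ is generated by the stabilizers of two vertices of the component, so it preserves the component. ∎

**Lemma 7.5.** *Every component of $X_N$ is a single edge or is $\mathrm{Mod}(S)$-invariant.*

*Proof.* Every component contains a half. Indeed, given a vertex $Z$, choose $A\in Z$ and $A'\in Z^\perp$. Then
$$Z,\quad Z^\perp,\quad \{A\}^{\perp\perp},\quad H(A,A')$$
is an edge path.

Suppose that the component of a half $R$ is not a single edge. After exchanging $R$ and $R^c$ if necessary, $R^c$ has a neighbour $Z\ne\{R\}$. We claim that there is an active domain $A\subset R$ with $\partial R\not\subset\partial A$.

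Take $A_0\in Z$. If $\partial R\not\subset\partial A_0$, put $A=A_0$. Otherwise $R^c$ is a member of $Z^\perp$. Since $Z^{\perp\perp}=Z\ne\{R\}$, the system $Z^\perp$ has another member $A$. It lies in $R$ and is disjoint from $A_0$. Each curve of $\partial R$ has only one side in $R$, and $A_0$ occupies that side. So $\partial R\not\subset\partial A$, as claimed.

Now $H(A,R^c)$ strictly contains $R^c$, so its complement is a half strictly contained in $R$. Lemma 7.4 applies. ∎

### Proof of Theorem D

Let $A,A'$ be as in the hypothesis. The half $H(A,A')^c$ is connected, contains $A$ and is disjoint from $A'$. So it lies in the half $H(A',A)$. The inclusion is strict, because the non-annular component adjacent to both $A$ and $A'$ lies in the second half and outside the first. By Lemma 7.4, $X_N$ has an invariant component $X$.

Next we note that a finite-index subgroup $N'\le N_0$ has trivial centralizer in $\mathrm{Mod}^\pm(S)$. A centralizing element preserves $Y(N'\cap M_U)=\{U\}$ for every translate $U$ of $A$. It therefore moves all curves a bounded distance, and it is trivial by (R1).

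Let $\alpha\colon N_1\to N_2$ be an isomorphism between finite-index subgroups of $N$. Put $N_3=N_1\cap N_0\cap\alpha^{-1}(N_0)$, a normal subgroup of finite index in $N_1$. By Lemma 7.2, $\alpha|_{N_3}$ induces an automorphism $\varphi$ of $X_N$. The component $X'=\varphi(X)$ is infinite, so it is invariant by Lemma 7.5.

Apply Theorem A to $\varphi\colon X\to X'$, and put $f=\rho(\varphi)$. Let $n\in N_3$. For every vertex $v$ of $X$, both $fn\,\kappa(v)$ and $\alpha(n)f\,\kappa(v)$ lie within distance $D$ of
$$\kappa(\varphi(nv))=\alpha(n)\,\kappa(\varphi v).$$
So $fn$ and $\alpha(n)f$ are at bounded distance as maps of $\mathcal C(S)$. By (R1), $\alpha(n)=fnf^{-1}$ for all $n\in N_3$.

For $n\in N_1$ and $m\in N_3$ we now have
$$\alpha(n)\,fmf^{-1}\,\alpha(n)^{-1}=\alpha(nmn^{-1})=f\,nmn^{-1}f^{-1}.$$
Thus $n^{-1}f^{-1}\alpha(n)f$ centralizes $N_3$, and is trivial. So $\alpha$ is conjugation by $f$ on all of $N_1$. The element $f$ is unique, again because the centralizer is trivial. If $N$ is normal in $\mathrm{Mod}^\pm(S)$, it follows that $\mathrm{Mod}^\pm(S)\to\mathrm{Aut}\,N\to\mathrm{Comm}\,N$ are isomorphisms.

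Finally, suppose that $g\ge2k+1$, where $k=\hat g(N)$. The subsurface $Q$ in the definition of $\hat g(N)$ is active by Lemma 7.1(1). Hence so is every subsurface of genus $k$ with one boundary circle. Two disjoint such subsurfaces have a connected complement of genus $g-2k\ge1$, so the hypothesis of the theorem holds. ∎
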